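\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ul}{\underline}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fP}{\mathfrak{P}}
\numberwithin{equation}{section}

\title[Wave action and radiation stress]{Full justification of the wave action and radiation stress equations for nonlinear water waves}
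\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Water waves; phase-averaged models; rigorous justification; bathymetry; random data}
\subjclass[2020]{Primary: 76B15; Secondary: 35Q35, 35R60}

\begin{document}

\begin{abstract}
We derive the phase-averaged equations of coastal oceanography from the nonlinear gravity water waves equations, in one and two horizontal dimensions. The background is any smooth irrotational Saint-Venant flow with positive depth over any smooth bottom. On it we place a sea of short waves, with wavelength comparable to the depth, steepness $\sqrt\mu$ and a continuous spectrum, where $\mu$ is the shallow water parameter. Such data are unbounded in $H^s$ for every $s>1$ as $\mu\to0$. We prove that the solution exists as long as the Saint-Venant flow is smooth, that its spectrum obeys the wave action balance, and that its mean is corrected at order $\mu$ by the radiation stress of Longuet-Higgins and Stewart. For Gaussian seas these statements hold with probability $1-O(\mu^\infty)$, with a rate, and without any assumption on the geometry of the rays.
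\end{abstract}
\maketitle

\section{Introduction}

This article is about short gravity waves riding on a large shallow water flow, in horizontal dimension $d\in\{1,2\}$. Oceanographers describe this situation by three sets of equations. The long waves solve the Saint-Venant system
\begin{equation}\label{SV}
\begin{cases}
\partial_T\ul\zeta+\nabla_X\cdot(hU)=0,\\
\partial_T\ul\Psi+\ul\zeta+\frac12|U|^2=0,
\end{cases}
\qquad h=1+\ul\zeta-b,\quad U=\nabla_X\ul\Psi,
\end{equation}
where $\ul\zeta$ is the surface elevation, $U$ the current and $b$ the bathymetry. The short waves are represented by an action density $N(T,X,\xi)\ge0$, which obeys the \emph{wave action balance}
\begin{equation}\label{action}
\partial_TN+\nabla_\xi\omega\cdot\nabla_XN-\nabla_X\omega\cdot\nabla_\xi N=0,
\qquad \omega=U\cdot\xi+\sigma,\quad \sigma=\sqrt{|\xi|\tanh(h|\xi|)}.
\end{equation}
Finally, the short waves induce a mean elevation $\zeta^\sharp$ and a mean current $U^\sharp$ through
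\begin{equation}\label{mean}
\begin{cases}
\partial_T\zeta^\sharp+\nabla_X\cdot\big(hU^\sharp+\zeta^\sharp U+\int\xi N\,d\xi\big)=0,\\
\partial_TU^\sharp+\nabla_X\big(\zeta^\sharp+U\cdot U^\sharp+\int\partial_h\sigma\,N\,d\xi\big)=0.
\end{cases}
\end{equation}
If $q^\sharp$ denotes the flux in the first line, then \eqref{action} turns the second line into
\begin{gather*}
\partial_Tq^\sharp+\nabla_X\cdot(U\otimes q^\sharp+q^\sharp\otimes U-\zeta^\sharp U\otimes U)+h\nabla_X\zeta^\sharp+\zeta^\sharp\nabla_X\ul\zeta=-\nabla_X\cdot S,\\
S=\int\big(\xi\otimes\nabla_\xi\sigma+h\,\partial_h\sigma\,\mathrm{Id}\big)N\,d\xi .
\end{gather*}
This is the linearized momentum balance forced by the \emph{radiation stress} $S$.

The radiation stress is due to Longuet-Higgins and Stewart \cite{LHS}, and it accounts for wave set-down and infragravity waves. The conservation of wave action is due to Whitham \cite{Whitham} and to Bretherton and Garrett \cite{BG}. With source terms added, \eqref{action} is the equation solved by operational wave forecasting codes \cite{Komen,SWAN}. These derivations are formal, as are the recent coupled models such as \cite{VY}.

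Our goal is to derive \eqref{action} and \eqref{mean} from the water waves equations. Let $H_0$ be the typical depth and $L$ the length scale of the bottom and of the current. The regime is the following.
\begin{itemize}
\item The shallow water parameter $\mu=H_0^2/L^2$ is small.
\item The long waves and the bottom have amplitude of order $H_0$. Thus the usual nonlinearity and bathymetry parameters $\varepsilon,\beta$ are set equal to one.
\item The short waves have wavelength of order $H_0$ and amplitude of order $\sqrt\mu H_0$, and they fill a region of size $L$.
\end{itemize}
At this amplitude the velocity gradient of the short waves is as large as that of the current. Their radiation stress is as large as the dispersive terms of the Green-Naghdi equations.

When there are no short waves, the shallow water limit is well understood. Alvarez-Samaniego and Lannes \cite{ASL} and Iguchi \cite{Iguchi} justified it for Sobolev data, and \cite{ASL} covers the Green-Naghdi equations; see the book \cite{Lannes}, and \cite{MG,FM} for large times over a variable bottom. Full dispersion models were introduced to describe higher frequencies, such as the free harmonics released behind a submerged bar. Emerald and Paulsen \cite{EP} fully justified a Whitham-Green-Naghdi system for $d=1$, with precision $O(\mu^2(\varepsilon+\beta))$, and their paper is the starting point of this one. These justification theorems require data bounded in a Sobolev space of high order $s$. Waves of length $H_0$ must then have amplitude $O(\mu^{s/2})$, so the waves that motivate full dispersion are essentially absent. There is also an obstruction in the model. Freezing the coefficients of the system of \cite{EP} at depth $h$ gives the squared intrinsic frequency
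\[
\frac{h|\xi|^2}{1+h^2(|\xi|\coth|\xi|-1)},
\]
which agrees with $\sigma^2$ for all $\xi$ only if $h=1$.

For short waves in a slowly varying medium, the mathematical results we know are linear. The Dirichlet-Neumann operator was analyzed semiclassically in \cite{DZ,ADNR}. Kirkeby and Halsne \cite{KH}, in the work closest to ours, obtain \eqref{action} by Wigner transform from a linear system with a prescribed current and bottom. The radiation stress is a quadratic effect and is not visible in such a system. On the nonlinear side, the Schr\"odinger approximation has been justified for one wave packet on water at rest, of infinite or constant depth \cite{TW,DSW}. Deng, Ionescu and Pusateri \cite{DIP} construct random solutions of large total energy for $d=1$, on still deep water, and for more wave periods than we need here. To our knowledge, neither \eqref{action} nor \eqref{mean} has been derived from the nonlinear equations in the presence of a large current or bathymetry.

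A full justification has three parts:
\begin{itemize}
\item the oscillating solution of the water waves equations exists for $T=O(1)$, that is, for $O(\mu^{-1/2})$ wave periods;
\item its local spectrum converges to a solution of \eqref{action};
\item its mean part, which is $\sqrt\mu$ times smaller than the oscillations, is given by \eqref{mean}.
\end{itemize}
We prove all three.

\subsection{Definitions and notation}
\begin{itemize}
\item We set $\nu=\sqrt\mu$, $\ell=\nu^{-d/2}$ and $\Lambda=|\log\mu|^{3/4}$. Note that $\nu\ell\le1$, and that $e^{C\Lambda}=O(\nu^{-\kappa})$ for all $C,\kappa>0$. Implicit constants do not depend on $\mu$, which is always small.
\item The variables $(T,X)$ are called slow, and $(t,x)=(T,X)/\nu$ fast. The symbols $\nabla$, $\partial^\gamma$ and $D=-i\nabla$ refer to $x$, so that $D=\sqrt\mu D_X$. A family of functions is \emph{slow} if it is bounded in $H^\infty(\R^d_X)$, together with its $T$-derivatives.
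\item $\langle f,g\rangle=\int f\bar g\,dX$, and $\|\cdot\|_{L^2}$ is the associated norm. The norms of $H^s$ and $W^{s,\infty}$ in the fast variable are $|\cdot|_s$ and $|\cdot|_{s,\infty}$, and $(f,g)=\int f\bar g\,dx$. Thus $|f|_0=\ell\|f\|_{L^2}$.
\item For a pair $u=(\eta,\phi)$ we put $\|u\|_s=|\eta|_s+|\nabla\phi|_{s-1}$ and $\|u\|_{s,\infty}=|\eta|_{s,\infty}+|\nabla\phi|_{s-1,\infty}$. For a triple $(\eta,\phi,b)$ we add $|b|_{s,\infty}$ to the second norm.
\item For a symbol $p(T,X,\xi)$, the operator $\Op(p)$ is the Weyl quantization of $p(\nu t,\nu x,\xi)$ in the fast variable, and $p(X,D)$ is its left quantization.
\end{itemize}

\subsection{Main results}
In the slow variables, the water waves equations are
\begin{equation}\label{WW}
\begin{cases}
\partial_T\zeta-\frac1\mu\mathcal G^\mu[\zeta,b]\Psi=0,\\[2pt]
\partial_T\Psi+\zeta+\frac12|\nabla_X\Psi|^2-\dfrac\mu2\,\dfrac{(\frac1\mu\mathcal G^\mu[\zeta,b]\Psi+\nabla_X\zeta\cdot\nabla_X\Psi)^2}{1+\mu|\nabla_X\zeta|^2}=0.
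\end{cases}
\end{equation}
Here $\mathcal G^\mu[\zeta,b]\Psi=(\partial_z\Phi-\mu\nabla_X\zeta\cdot\nabla_X\Phi)|_{z=\zeta}$, where $\mu\Delta_X\Phi+\partial_z^2\Phi=0$ in $\{-1+b<z<\zeta\}$, with $\Phi=\Psi$ on the surface and no flux through the bottom.

\begin{Def}[Background flow]\label{background}
Throughout the paper we fix $T_*>0$, $b\in H^\infty(\R^d)$, and a solution of \eqref{SV} such that $(\ul\zeta,U)\in C^\infty([0,T_*];H^\infty)$ and $h\ge h_0>0$.
\end{Def}

We also fix $M>0$ and a compact annulus $\mathcal C_0\subset\R^d\setminus\{0\}$. Since $|\nabla_X\omega|\lesssim|\xi|$, the Hamiltonian rays of $\omega$ issued from $\R^d\times\mathcal C_0$ keep their frequency in a compact annulus $\mathcal C_1$ up to time $T_*$. Choose radial cutoffs $\chi_1,\chi_2,\chi\in C_c^\infty(\R^d\setminus\{0\})$ such that $\chi_1=1$ near $\mathcal C_1$, $\chi_2=1$ near $\operatorname{supp}\chi_1$, and $\chi=1$ near $\operatorname{supp}\chi_2$. Define the real operators
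\[
\mathsf S_\pm=\Op(\chi\sigma^{\pm1/2})\chi(D).
\]
The short waves are described by a complex amplitude $A$, which solves the linear unitary equation
\begin{equation}\label{amp}
i\sqrt\mu\,\partial_TA=\Op(\chi\omega)A,\qquad A|_{T=0}=A_0 .
\end{equation}

\begin{Def}[Admissible amplitude]\label{admissible}
We call $A_0$ admissible if its Fourier transform in $x$ is supported in $\mathcal C_0$, if $\|A_0\|_{L^2}\le M$, and if $|A|\le\Lambda$ on $[0,T_*]\times\R^d$.
\end{Def}

The last condition involves only the linear equation \eqref{amp}. It rules out coherent focusing, and Theorem \ref{T3} shows that random seas satisfy it. We consider the data
\begin{equation}\label{data}
\zeta=\ul\zeta+\sqrt{2\mu}\,\re\mathsf S_+A_0,\qquad \Psi=\ul\Psi+\sqrt2\,\mu\,\im\mathsf S_-A_0\qquad\text{at }T=0 .
\end{equation}

\begin{thm}[Long time existence]\label{T1}
There is $\mu_0>0$ such that, for $\mu\le\mu_0$ and every admissible $A_0$, problem \eqref{WW}, \eqref{data} has a unique solution with $(\zeta,\nabla_X\Psi)\in C([0,T_*];H^\infty)$. For every $\kappa>0$ it satisfies, uniformly on $[0,T_*]$,
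\[
\big\|\zeta-\ul\zeta-\sqrt{2\mu}\,\re\mathsf S_+A\big\|_{L^2}+\big\|\nabla_X\big(\Psi-\ul\Psi-\sqrt2\,\mu\,\im\mathsf S_-A\big)\big\|_{L^2}\le C_\kappa\,\mu^{1-\kappa}.
\]
\end{thm}

Let $(\zeta^0,\Psi^0)$ be the solution without short waves, which corresponds to $A_0=0$. From the nonlinear solution we extract the amplitude of its short waves and the flow that they induce:
\begin{equation}\label{obs}
a=\frac{\mathsf S_-(\zeta-\ul\zeta)}{\sqrt{2\mu}}+i\,\frac{\mathsf S_+(\Psi-\ul\Psi)}{\sqrt2\,\mu},
\qquad \mathbf Y=\frac1\mu\big(\zeta-\zeta^0,\ \nabla_X\Psi-\nabla_X\Psi^0\big).
\end{equation}
A sequence of amplitudes $A_0$, with $\mu\to0$, has Wigner measure $N_0$ if $\langle\Op(p)A_0,A_0\rangle\to\int p\,dN_0$ for all $p\in C_c^\infty(\R^{2d})$. Every sequence bounded in $L^2$ has a subsequence with a Wigner measure \cite{GMMP}.

\begin{thm}[Full justification]\label{T2}
Consider a sequence of admissible amplitudes with Wigner measure $N_0$. Let $N$ solve \eqref{action} with datum $N_0$, and let $(\zeta^\sharp,U^\sharp)\in C([0,T_*];H^{-3})$ solve \eqref{mean} with zero data. Then for all $T\in[0,T_*]$, $p\in C_c^\infty(\R^{2d})$ and $\varphi\in H^\infty(\R^d;\R^{1+d})$,
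\begin{align}
\langle\Op(p)a(T),a(T)\rangle-\int p\,dN(T)&\longrightarrow0,\label{lim1}\\
\langle\mathbf Y(T),\varphi\rangle-\langle(\zeta^\sharp,U^\sharp)(T),\varphi\rangle&\longrightarrow0.\label{lim2}
\end{align}
\end{thm}

The standard model of a sea state is a Gaussian field with a prescribed local spectrum. Let $N_0=n_0^2$, where $n_0\in C_c^\infty(\R^d\times(\R^d\setminus\{0\}))$ is real. Choose $\mathcal C_0$ and a real $\chi_0\in C_c^\infty(\mathcal C_0)$ with $\chi_0(\xi)=1$ near the support of $n_0$, and take $M^2=1+\iint N_0$. With $W$ a standard complex white noise, set
\begin{equation}\label{gauss}
A_0=\chi_0(D)\int n_0(X,\xi)\,e^{iX\cdot\xi/\sqrt\mu}\,dW(\xi).
\end{equation}

\begin{thm}[Gaussian seas]\label{T3}
Fix $p$ and $\varphi$ as above, $\kappa>0$ and $j\in\N$. There is $C$ such that, for each $\mu\le\mu_0$ and each $T\in[0,T_*]$, the following holds with probability at least $1-C\mu^j$. The amplitude \eqref{gauss} is admissible, so that Theorem \ref{T1} applies, and the left-hand sides of \eqref{lim1} and \eqref{lim2} have modulus at most $C\mu^{d/4-\kappa}$.
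\end{thm}

\begin{remark}
No restriction is placed on the Froude number of the current or on the rays. They may cross, be trapped over a shoal, or be blocked by an opposing current.
\end{remark}

\begin{remark}
The solution $(\zeta^0,\Psi^0)$ falls within the classical theory. On the time intervals given in \cite{ASL} and, for $d=1$, in \cite{EP}, the elevation $\zeta^0$ is within $O(\mu^2)$ of the Green-Naghdi or Whitham-Green-Naghdi elevation $\zeta^{\rm GN}$. There Theorem \ref{T2} gives
\[
\zeta=\zeta^{\rm GN}+\mu\,\zeta^\sharp+o(\mu)\qquad\text{in the sense of distributions.}
\]
This identifies the term that those models miss when the short waves are not resolved.
\end{remark}

\begin{remark}
The flow is irrotational and unforced. At steepness $\sqrt\mu$, the four-wave energy transfer and the refraction by $(\zeta^\sharp,U^\sharp)$ are of higher order, and we make no claim about them.
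\end{remark}

\subsection{Outline}
In the fast variables we must follow, for a time $\nu^{-1}$, a perturbation of height $\nu$ and $L^2$ norm $\nu\ell$. For $d=2$ this norm is not small. Section \ref{S2} therefore estimates the Dirichlet-Neumann operator in terms of $L^\infty$ norms of the surface. It also sets up a bilinear calculus. The quadratic interactions are nonresonant except at output frequencies $O(\nu)$, where the mean flow lives, and the calculus is uniform down to that scale.

In Section \ref{S3} we build an approximate solution with residual $O(\nu^3\Lambda^2\ell)$. The resulting error is of size $e^{C\Lambda}\nu^2\ell$ in $H^s$. For $d=2$ this is slightly too large for the energy method to close by the Sobolev embedding. Section \ref{S4} recovers a power of $\nu$ from the dispersion of the error itself. The energy estimate is in Section \ref{S5}. Theorem \ref{T1} is proved in Section \ref{S6}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S7}.

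\section{Preliminary results}\label{S2}

From now on we use the fast variables and put $\psi=\Psi/\nu$, $Z=(\zeta,\psi)$ and $\bZ=(\zeta,\psi,b)$. Then \eqref{WW} becomes the same system with $\mu=1$. We write it as
\begin{gather*}
\partial_tZ=F(\bZ)=\Big(G\psi,\ -\zeta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\zeta|^2)w^2\Big),\\
G=\mathcal G^1[\zeta,b],\qquad w=\frac{G\psi+\nabla\zeta\cdot\nabla\psi}{1+|\nabla\zeta|^2},\qquad V=\nabla\psi-w\nabla\zeta,\qquad \fa=1+\partial_tw+V\cdot\nabla w .
\end{gather*}
Underlined quantities are evaluated at the background $\ul Z=(\ul\zeta,\ul\Psi/\nu)$. All the states we meet have $(\zeta,\nabla\psi,b)\in H^\infty$, so only the size of their norms is at issue. A pair is identified with the triple whose last entry is zero when it is used as a variation of $\bZ$.

\subsection{Classical estimates}
We use the following published results.

\smallskip\noindent\emph{Local existence} \cite[Theorem 4.16]{Lannes}. Data of sufficiently high Sobolev regularity, for which the depth $1+\zeta-b$ and the Taylor coefficient $\fa$ have positive lower bounds, generate a unique solution. Its lifespan is bounded below in terms of these lower bounds and of the Sobolev norms of the data and of $b$.

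\smallskip\noindent\emph{Shape derivative} \cite[Theorem 3.21]{Lannes}. The derivative of $G\psi$ with respect to $\zeta$ in the direction $\eta$ is $-G(w\eta)-\nabla\cdot(V\eta)$. It follows that, for $u=(\eta,\dot\psi)$,
\begin{equation}\label{dF}
dF(\bZ)u=-V\cdot\nabla u+(1,w)\,\Gamma-(0,\eta),\qquad \Gamma=G(\dot\psi-w\eta)-\eta\nabla\cdot V .
\end{equation}
In terms of the good unknown $\phi=\dot\psi-w\eta$, and for any time-dependent $Z$, the equation $\partial_tu-dF(\bZ)u=(f_1,f_2)$ is equivalent to
\begin{equation}\label{good}
\partial_t\eta+\nabla\cdot(V\eta)-G\phi=f_1,\qquad \partial_t\phi+V\cdot\nabla\phi+\fa\eta=f_2-wf_1 .
\end{equation}

\smallskip\noindent\emph{Symbolic calculus} \cite{Zworski}. If $p$ has bounded derivatives, $\Op(p)$ is bounded on $L^2$. If $p$ also has compact support in $\xi$, then $\Op(p)$ maps $L^2$ to $H^s$ and $L^\infty$ to $W^{s,\infty}$, and it differs from $p(X,D)$ by $O(\nu)$ in these operator norms. The Weyl symbol of $\Op(p)\Op(q)$ is $pq+\frac\nu{2i}\{p,q\}+O(\nu^2)$, where $\{p,q\}=\nabla_\xi p\cdot\nabla_Xq-\nabla_Xp\cdot\nabla_\xi q$. It is $O(\nu^\infty)$ when the supports are at positive distance. We also use the $L^2$ boundedness and the composition theorem for the classes $S^j_{1,0}$.

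\smallskip\noindent\emph{Egorov's theorem} \cite{Robert,Zworski}. Let $\mathsf U(T)$ be the propagator of \eqref{amp} and $\cR_T$ the Hamiltonian flow of $\chi\omega$. If $p$ has bounded derivatives, then on $L^2$
\begin{equation}\label{egorov}
\mathsf U(T)^*\Op(p)\mathsf U(T)=\Op(p\circ\cR_T)+O(\nu).
\end{equation}
There is a complete expansion in $\nu$, all of whose terms are supported in $\operatorname{supp}(p\circ\cR_T)$.

\smallskip
Apply this with $p=(1-\chi_1)^2$, and interpolate with the crude bound $|A|_s\lesssim\nu^{-1}|A_0|_0$. For $A_0$ with spectrum in $\mathcal C_0$ we get
\begin{equation}\label{loc}
|(1-\chi_1(D))A|_s\lesssim\nu^j|A_0|_0\qquad\text{for all }s,j .
\end{equation}
The same holds for any cutoff equal to one near $\mathcal C_1$. Such cutoffs may therefore be inserted or removed at the cost of $O(\nu^\infty)$, and we do so without comment. In particular, admissible amplitudes satisfy
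\begin{equation}\label{Abounds}
|A|_s\lesssim\ell,\qquad |A|_{s,\infty}\lesssim\Lambda\qquad\text{for all }s .
\end{equation}

\subsection{Properties of $G$}
Flatten the fluid domain onto $\R^d\times(-1,0)$ by $(x,z)\mapsto(x,\Theta)$, where $\Theta=\zeta+(1+\zeta-b)z$. The potential then solves
\[
\nabla_{x,z}\cdot P\nabla_{x,z}\Phi=0,\qquad
P=\begin{pmatrix}\partial_z\Theta\,\mathrm{Id}&-\nabla\Theta\\-\nabla\Theta^{\top}&(1+|\nabla\Theta|^2)/\partial_z\Theta\end{pmatrix},
\]
with $\Phi=\psi$ at $z=0$ and zero conormal derivative at $z=-1$. Let $\cV\psi$ be the integral in $z$ of the horizontal part of $P\nabla_{x,z}\Phi$. For any extension $\phi^\dagger$ of $\phi$ to the strip,
\begin{equation}\label{green}
G\psi=-\nabla\cdot\cV\psi,\qquad (G\psi,\phi)=\iint P\nabla_{x,z}\Phi\cdot\nabla_{x,z}\phi^\dagger .
\end{equation}
We set $\fP=|D|(1+|D|)^{-1/2}$. The next lemma is a variant of \cite[Chapter 3]{Lannes} in which no $L^2$ norm of the surface or of the bottom appears.

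\begin{lemma}\label{elliptic}
Let $s\in\N$, and let $(\zeta,b)$ range in a bounded subset of $W^{s+4,\infty}$ on which $1+\zeta-b\ge h_0/2$. Then $(G\psi,\psi)\simeq|\fP\psi|_0^2$, and
\[
|\cV\psi|_s\lesssim|\nabla\psi|_s,\qquad |\cV\psi|_{s,\infty}\lesssim|\nabla\psi|_{s+2,\infty},\qquad |G\psi|_{s'}\lesssim|\nabla\psi|_{s'}\quad(s'\in[0,s]).
\]
The differentials of every order of $\cV$ and $G$ with respect to $(\zeta,b)\in W^{s+4,\infty}$ obey the same three bounds. Moreover, for a real vector field $V(x)$,
\begin{equation}\label{comm}
|(G\psi,V\cdot\nabla\psi)|+|([\partial_t,G]\psi,\psi)|\lesssim\big(|\nabla V|_{0,\infty}+(1+|V|_{0,\infty})|\nabla_{t,x}(\zeta,b)|_{1,\infty}\big)|\fP\psi|_0^2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $g$ vanishes at $z=0$, and that $\iint P\nabla_{x,z}g\cdot\nabla_{x,z}g'=\iint f\cdot\nabla_{x,z}g'$ for all $g'$ vanishing at $z=0$. Coercivity and differentiation in $x$ give
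\begin{equation}\label{LM}
\|\nabla_{x,z}g\|_{L^2_zH^j_x}\lesssim\|f\|_{L^2_zH^j_x},\qquad 0\le j\le s+2 .
\end{equation}
By the Poincar\'e inequality in $z$, this remains true with the weight $e^{-c\langle x-x_0\rangle}$ on both sides, for a small $c>0$ and uniformly in $x_0$. Take $g=\Phi-\psi$ and $f=-P(\nabla\psi,0)$. The unweighted estimate gives the first bound on $\cV$. The weighted one and the Sobolev embedding give the second.

The extension $\psi^\dagger=e^{z|D|}\psi$ satisfies $\|\nabla_{x,z}\psi^\dagger\|_{L^2H^j}\simeq|\fP\psi|_j\simeq|\nabla\psi|_{j-1/2}$ for every real $j$. Taking $g=\Phi-\psi^\dagger$ and using \eqref{green}, we find $|G\psi|_{j-1/2}\lesssim|\nabla\psi|_{j-1/2}$ for $j=0,\dots,s+1$, and we interpolate. The equivalence $(G\psi,\psi)\simeq|\fP\psi|_0^2$ follows from the Dirichlet principle, by comparison with the flat strip. A variation $P'$ of $P$ produces a variation of $\Phi$ that solves the problem above with $f=-P'\nabla_{x,z}\Phi$. Since $P$ is a smooth function of $(\zeta,b,\nabla\zeta,\nabla b)$, iteration gives the bounds on the differentials.

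For \eqref{comm}, take $\phi^\dagger=V\cdot\nabla\Phi$ in \eqref{green} and integrate by parts in $x$. What remains is a quadratic form in $\nabla_{x,z}\Phi$ with coefficients of type $P\nabla V$ and $V\cdot\nabla P$. Finally, $([\partial_t,G]\psi,\psi)=\iint\partial_tP\,\nabla_{x,z}\Phi\cdot\nabla_{x,z}\Phi$.
\end{proof}

\begin{cor}\label{multi}
There is an absolute integer $k_0$ with the following property. Let $s\in\N$, $\|\bZ\|_{s+k_0,\infty}\lesssim1$ and $1+\zeta-b\ge h_0/2$. Then $\cV\psi$, $w$, $V$ and $F$ are smooth functions of $\bZ$ for this norm, with values in $W^{s,\infty}$ and bounded differentials. For $j\ge1$, a pair $u$ and triples $Y_i$, we have $d^jF(\bZ)(u,Y_2,\dots,Y_j)=(\nabla\cdot f_1,f_2)$ with
\begin{equation}\label{multiest}
|f_1|_s+|\nabla\cdot f_1|_s+|f_2|_s\lesssim\|u\|_{s+1}\prod_{i=2}^j\|Y_i\|_{s+k_0,\infty}.
\end{equation}
\end{cor}

\begin{proof}
The first claim follows from the $W^{s,\infty}$ bounds on $\cV$. The first component of \eqref{dF} is $-\nabla\cdot(\cV(\dot\psi-w\eta)+V\eta)$. Differentiate \eqref{dF} in the directions $Y_i$ and use the $H^s$ bounds on $\cV$ and $G$.
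\end{proof}

We now describe $G$ at the background. Put $\theta(T,X,\xi)=\tanh(h|\xi|)/|\xi|$, a smooth symbol with $|\xi|^2\theta=\sigma^2$. Part (ii) below is known \cite{DZ,ADNR,KH}; we prove it in the form we need.

\begin{lemma}\label{slowG}
For every $s\in\N$:
\begin{itemize}
\item[(i)] $|\ul\cV\phi-\theta(X,D)\nabla\phi|_s\lesssim\nu|\nabla\phi|_s$;
\item[(ii)] $|(\ul G-\Op(\sigma^2))\chi(D)\phi|_s\lesssim\nu^2|\phi|_0$;
\item[(iii)] if $\nabla_X\varphi$ is slow, then $\ul\cV(\varphi/\nu)=h\nabla_X\varphi+\nu^2R$ with $R$ slow.
\end{itemize}
\end{lemma}

\begin{proof}
At the background, $P=\operatorname{diag}(h\,\mathrm{Id},1/h)+O(\nu)$. Let $a_0=\cosh(h(z+1)|\xi|)/\cosh(h|\xi|)$ and $\Phi_0=a_0(X,z,D)\phi$. Since $a_0-1$ vanishes to second order at $\xi=0$, all derivatives of $\Phi_0$ are operators applied to $\nabla\phi$. Up to $O(\nu|\nabla\phi|_s)$ in $L^2H^s$, the field $P\nabla_{x,z}\Phi_0$ equals
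\[
\big(h\,a_0(X,z,D)\nabla\phi,\ h^{-1}\partial_za_0(X,z,D)\phi\big).
\]
The divergence of this field is $\nu\nabla_X(ha_0)(X,z,D)\cdot\nabla\phi$, and its vertical component vanishes at $z=-1$. Interior and bottom sources can be put in the form required by \eqref{LM} by integrating in $z$. Applying \eqref{LM} to $\Phi-\Phi_0$ gives (i), because $\int_{-1}^0ha_0\,dz=\theta$.

For (ii) we use $(a_0+\nu a_1)(X,z,D)\chi(D)\phi$. To cancel the terms of order $\nu$ we solve $h^{-1}\partial_z^2a_1-h|\xi|^2a_1=f$, with $a_1=0$ at $z=0$ and $\partial_za_1$ prescribed at $z=-1$. Each term of $f$ and of the bottom datum is a real vector dotted with $i\xi$, so $a_1$ is purely imaginary. By \eqref{LM} and \eqref{green},
\[
\ul G\chi(D)=(\sigma^2+i\nu g_1)(X,D)\chi(D)+O(\nu^2)=\Op(\sigma^2+i\nu g_2)\chi(D)+O(\nu^2)
\]
from $L^2$ to $H^s$, where $g_1,g_2$ are real and independent of $\nu$. Both $\ul G$ and $\Op(\sigma^2)$ are symmetric. Evaluate the quadratic forms on $\chi(D)(\varphi(X)e^{ix\cdot\xi})$ and take imaginary parts. This gives $g_2=0$ on $\operatorname{supp}\chi$, and (ii) follows.

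Part (iii) is the classical shallow water expansion of the vertically averaged velocity \cite[Section 3.6]{Lannes}.
\end{proof}

By (iii), the functions $\ul w/\nu$, $(\ul V-U)/\nu^2$ and $(\ul\fa-1)/\nu^2$ are slow. By \eqref{SV}, $\partial_t\ul Z-F(\ul\bZ)=(\nu^3R_1,\nu^2R_2)$ with $R_1,R_2$ slow. Introduce
\[
\cD=\partial_t+U\cdot\nabla,\qquad \cL(\eta,\phi)=(-U\cdot\nabla\eta+\ul G\phi,\ -U\cdot\nabla\phi-\eta).
\]
Using \eqref{dF}, we obtain for $s\ge1$
\begin{equation}\label{bgres}
\|\partial_t\ul Z-F(\ul\bZ)\|_s\lesssim\nu^3\ell,\qquad \|(dF(\ul\bZ)-\cL)u\|_s\lesssim\nu\|u\|_{s+1}.
\end{equation}

\subsection{Properties of $\sigma$}
We write $\sigma(\xi)$, or $\sigma(\lambda)$ with $\lambda=|\xi|$, and leave the dependence on $h$ implicit.

\begin{lemma}\label{disp}
The function $\sigma$ is increasing and $-\sigma''(\lambda)\gtrsim\min(\lambda,\lambda^{-3/2})$. There is $c>0$ such that, for $\xi,\xi'\in\operatorname{supp}\chi$ and $k=\xi+\xi'$,
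\begin{equation}\label{nonres}
\sigma(\xi)+\sigma(\xi')\ge\sigma(k)+c,\qquad |\sigma(\xi)-\sigma(\xi')|\le(1-c)\,\sigma(k).
\end{equation}
All bounds are uniform for $h$ in a compact subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
By scaling we may take $h=1$. With $\mathrm t=\tanh\lambda$,
\[
-4\sigma^3\sigma''=\big(\mathrm t-\lambda(1-\mathrm t^2)\big)^2+4\lambda^2\mathrm t^2(1-\mathrm t^2),
\]
which gives the bound on $\sigma''$. As $\sigma(0)=0$, the function $\sigma$ is strictly subadditive, and the first inequality follows by compactness. Let $\lambda_0>0$ be a lower bound for $|\xi|$ on $\operatorname{supp}\chi$. By concavity, $|\sigma(\xi)-\sigma(\xi')|\le\int_0^{|k|}\sigma'(\lambda_0+\lambda)\,d\lambda$. For bounded $\lambda$ we have $\sigma'(\lambda_0+\lambda)\le(1-c)\sigma'(\lambda)$.
\end{proof}

\subsection{Bilinear estimates}
For a symbol $q(T,X,\xi,k)$, which may depend on $\nu$, define
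\[
B_q(f,g)(x)=(2\pi)^{-2d}\iint e^{ix\cdot k}\,q(\nu t,\nu x,\xi,k)\,\hat f(\xi)\,\hat g(k-\xi)\,d\xi\,dk .
\]
We write $q\in\Sigma^j$ if $q$ is supported in a fixed ball in $\xi$ and
\[
|\partial^\alpha_{T,X,\xi}\partial_k^\gamma q|\lesssim(\nu+|k|)^{j-|\gamma|}\qquad\text{for all }\alpha,\gamma .
\]
We call $q$ \emph{localized} if $\xi$ and $k-\xi$ lie in $\operatorname{supp}\chi_2$ on its support. We call it \emph{regular} if, in addition, all its derivatives are bounded. Regular symbols lie in $\Sigma^0\cap\Sigma^{-1}$, and also in $\Sigma^1$ if they vanish at $k=0$. Note that $\nu\Sigma^{-1}\subset\Sigma^0$.

Put $A_+=A$, $A_-=\bar A$ and $\omega_\pm=\chi\,(U\cdot\xi\pm\sigma)$, so that $\partial_tA_\pm=-i\Op(\omega_\pm)A_\pm$. For a pair of signs $(\iota,\iota')$ we abbreviate
\[
B_q=B_q(A_\iota,A_{\iota'}),\qquad \Omega=\iota\,\sigma(\xi)+\iota'\sigma(k-\xi).
\]
We write $f\equiv g$ when $|f-g|_s\lesssim\nu\Lambda\ell$ for every $s$.

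\begin{prop}\label{bilinear}
Let $A_0$ be admissible.
\begin{itemize}
\item[(i)] If $q\in\Sigma^0$, then $|B_q(f,g)|_s\lesssim|f|_{s,\infty}|g|_s$. In particular $|B_q|_s\lesssim\Lambda\ell$.
\item[(ii)] If $q\in\Sigma^{-1}$ is localized, then $\nabla B_q=B_{q'}$ with $q'=ikq+\nu\nabla_Xq\in\Sigma^0$, and $\ul GB_q\equiv B_{\sigma(k)^2q}$.
\item[(iii)] Suppose that $q$ is regular, or that $q\in\Sigma^0$ is localized and $\iota'=-\iota$. Then $\cD B_q\equiv-iB_{\Omega q}$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Write $q=\int e^{iy\cdot\xi}q_y(T,X,k)\,dy$. Then
\begin{equation}\label{rep}
B_q(f,g)=\int q_y(X,D)\big[f(\cdot+y)\,g\big]\,dy .
\end{equation}
In the slow variable, $q_y(X,D)$ has the symbol $q_y(X,\nu\Xi)$, where $\Xi$ is dual to $X$. By the definition of $\Sigma^0$, this symbol is in $S^0_{1,0}$, with seminorms that are uniform in $\nu$ and decay rapidly in $y$. This gives the bound for $s=0$. The commutator with $\nabla$ is $\nu(\nabla_Xq_y)(X,D)$, which gives the bound for all $s\in\N$.

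(ii) The formula for $\nabla B_q$ is immediate. By Lemma \ref{slowG}(i), $\ul GB_q\equiv-(ik\theta)(X,D)\cdot B_{q'}$, where $\theta$ is evaluated at the frequency $k$. In the slow variable, the symbol $k\theta$ is $\nu\,\Xi\,\theta(X,\nu\Xi)$, which is $\nu$ times a bounded family in $S^1_{1,0}$. Its composition with $q_y'$ in \eqref{rep} is therefore the product of the symbols, up to $\nu S^0_{1,0}$. Finally, $-ik\theta\cdot q'-\sigma(k)^2q\in\nu\Sigma^0$.

(iii) By (i) and \eqref{Abounds}, we may discard $\nu B_{\partial_Tq}$ and replace $\Op(\omega_\pm)$ by $\omega_\pm(X,D)$. Since $h-1$ and $U$ belong to $H^\infty$, we can write $\omega_\pm=\int e^{iX\cdot\vartheta}\omega_\pm^\vartheta(\xi)\,d\vartheta$, with a Dirac mass at $\vartheta=0$ included, and $\int\langle\vartheta\rangle^j\|\omega^\vartheta_\pm\|_{C^j}\,d\vartheta\lesssim1$ for all $j$. A change of variables gives $\partial_tB_q\equiv-iB_{\tilde q}$, where
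\[
\tilde q=\int e^{iX\cdot\vartheta}\Big[q(\xi+\nu\vartheta,k+\nu\vartheta)\,\omega_\iota^\vartheta(\xi)+q(\xi,k+\nu\vartheta)\,\omega_{\iota'}^\vartheta(k-\xi)\Big]d\vartheta .
\]
We remove the shifts. In the errors this creates, the seminorms and the radii of the $\xi$-supports grow at most polynomially in $\vartheta$, because the ratio of $\nu+|k+\nu\vartheta|$ to $\nu+|k|$ lies between $(1+|\vartheta|)^{-1}$ and $1+|\vartheta|$. The bounds of (i) can thus be integrated in $\vartheta$.

Removing the shift in $\xi$ costs a symbol in $\nu\Sigma^0$. Removing the shift in $k$ then costs
\[
\big[q(\xi,k+\nu\vartheta)-q(\xi,k)\big]\,\big[\omega_\iota^\vartheta(\xi)+\omega_{\iota'}^\vartheta(k-\xi)\big].
\]
If $q$ is regular, this is in $\nu\Sigma^0$. Otherwise the first factor is only in $\nu\Sigma^{-1}$. But then $\iota'=-\iota$, and the second factor vanishes at $k=0$ because $\omega_{-\iota}(-\xi)=-\omega_\iota(\xi)$. So the product is again in $\nu\Sigma^0$. We obtain $\partial_tB_q\equiv-iB_{(U\cdot k+\Omega)q}$, and we add $U\cdot\nabla B_q\equiv iB_{(U\cdot k)q}$.
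\end{proof}

\section{Consistency between \eqref{amp} and \eqref{WW}}\label{S3}

Let $A_0$ be admissible. We look for an approximate solution of the form
\[
Z^a=\ul Z+\nu u_1+\nu^2u_2 .
\]
The first profile is
\[
\phi_1=\sqrt2\,\im\mathsf S_-A,\qquad \eta_1=-\cD\phi_1,\qquad u_1=(\eta_1,\ \phi_1+\ul w\eta_1).
\]

\begin{lemma}\label{first}
For all $s\ge1$ we have $\|u_1\|_s\lesssim\ell$, $\|u_1\|_{s,\infty}\lesssim\Lambda$, and
\[
\big\|u_1-\sqrt2\,(\re\mathsf S_+A,\ \im\mathsf S_-A)\big\|_s\lesssim\nu\ell,\qquad \|\partial_tu_1-dF(\ul\bZ)u_1\|_s\lesssim\nu^2\ell .
\]
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{Abounds}. Consider the real operator
\[
\cD_0=\partial_t+i\Op(U\cdot\xi)=\cD+\tfrac\nu2\nabla_X\cdot U .
\]
For a symbol $p$ put $\dot p=\partial_Tp+\{U\cdot\xi,p\}$. By \eqref{amp} and the Weyl calculus, in every $H^s$ and with cutoffs omitted,
\[
\cD_0\Op(p)A=\Op\big(-i\sigma p+\nu\dot p+\tfrac\nu2\{\sigma,p\}\big)A+O(\nu^2\ell).
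\]
Take $p=\sigma^{-1/2}$, for which the bracket vanishes. This gives $\eta_1=\sqrt2\re\mathsf S_+A+O(\nu\ell)$, hence the third bound. A second application gives
\[
\cD_0^2\Op(p)A=\Op\big(-\sigma^2p-i\nu(\dot\sigma p+2\sigma\dot p)\big)A+O(\nu^2\ell),
\]
and $\dot\sigma p+2\sigma\dot p=0$. This cancellation is the conservation of wave action. By Lemma \ref{slowG}(ii) and $\{\sigma^2,p\}=0$, we get $(\cD_0^2+\ul G)\phi_1=O(\nu^2\ell)$. On the other hand,
\[
\partial_t\eta_1+\nabla\cdot(U\eta_1)=-\big(\cD_0+\tfrac\nu2\nabla_X\cdot U\big)\big(\cD_0-\tfrac\nu2\nabla_X\cdot U\big)\phi_1=-\cD_0^2\phi_1+O(\nu^2\ell).
\]
Since $\ul V-U$ and $\ul\fa-1$ are $O(\nu^2)$, the pair $(\eta_1,\phi_1)$ solves \eqref{good} at $\ul Z$ with right-hand sides $O(\nu^2\ell)$.
\end{proof}

\begin{lemma}\label{quad}
The pair $Q=\frac12d^2F(\ul\bZ)(u_1,u_1)$ has components
\[
Q_1=-\ul G(\eta_1\ul G\phi_1)-\nabla\cdot(\eta_1\nabla\phi_1+e_1),\qquad Q_2=\tfrac12\big((\ul G\phi_1)^2-|\nabla\phi_1|^2\big)+e_2,
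\]
where $e_1\equiv0$ and $e_2\equiv0$.
\end{lemma}

\begin{proof}
A prime denotes the derivative at $\ul\bZ$ in the direction $u_1$. Recall that $\nabla\ul\zeta$, $\ul w$, $\nabla\ul V$ and $\ul V-U$ are $O(\nu)$ in every $W^{s,\infty}$. In the numerator of $w'$, the terms $-\nabla\cdot(\ul V\eta_1)$ and $\nabla\eta_1\cdot U$ cancel up to $O(\nu\ell)$. Hence $w'=\ul G\phi_1+O(\nu\ell)$ and $V'=\nabla\phi_1+O(\nu\ell)$ in $H^s$. Differentiating \eqref{dF}, we find
\[
2Q_1=G'\phi_1-\ul G(w'\eta_1)-\nabla\cdot(V'\eta_1),\qquad 2Q_2\equiv-V'\cdot\nabla\phi_1+w'\,\ul G\phi_1 .
\]
The terms left out of $Q_2$ contain a factor $\ul w$ or $\nabla\cdot\ul V$. The shape derivative formula, applied to the potential $\phi_1$, gives $G'\phi_1=-\ul G(\tilde w\eta_1)-\nabla\cdot(\tilde V\eta_1)$, with $\tilde w=\ul G\phi_1+O(\nu\ell)$ and $\tilde V=\nabla\phi_1+O(\nu\ell)$. We conclude by $|\eta_1|_{s,\infty}+|\phi_1|_{s,\infty}\lesssim\Lambda$ and $\ul G=-\nabla\cdot\ul\cV$.
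\end{proof}

The second profile is a normal form in the sense of Shatah \cite{Shatah}, with a divisor regularized at the scale of the mean flow.

\begin{lemma}\label{second}
There is a real pair $u_2$ such that $\|u_2\|_s\lesssim\Lambda\ell$ and $\|(\partial_t-\cL)u_2-Q\|_s\lesssim\nu\Lambda\ell$ for all $s\ge1$.
\end{lemma}

\begin{proof}
Up to $O(\nu\ell)$ in every $H^s$,
\begin{equation}\label{modes}
(\eta_1,\ \nabla\phi_1,\ \ul G\phi_1)=\sum_{\iota=\pm}\Big[\frac{\chi_2}{\sqrt{2\sigma}}\,\big(\sigma,\ \iota\xi,\ -i\iota\sigma^2\big)\Big](X,D)A_\iota .
\end{equation}
The product of two such terms is a $B_q$ with $q$ regular. By Lemma \ref{quad} and Proposition \ref{bilinear}(ii), we have $Q_j\equiv\sum_{\iota,\iota'}B_{q_j}$. The symbols $q_1,q_2$ depend on the signs, they are regular, and $q_1$ vanishes at $k=0$. For each pair of signs define
\[
c_2=\frac{q_1+i\Omega q_2}{\Omega^2-\sigma(k)^2-\nu^2},\qquad c_1=q_2+i\Omega c_2 .
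\]
If $\iota=\iota'$, these symbols are regular by the first inequality in \eqref{nonres}. If $\iota=-\iota'$, then $\Omega$ and the numerator vanish at $k=0$, and the smooth function $\Omega^2-\sigma(k)^2$ vanishes there to second order. By the second inequality in \eqref{nonres}, the modulus of the denominator is comparable to $(\nu+|k|)^2$. In both cases $c_2\in\Sigma^{-1}$ and $c_1\in\Sigma^0$.

Set $u_2=\re\sum_{\iota,\iota'}(B_{c_1},B_{c_2})$. Proposition \ref{bilinear} gives $\|u_2\|_s\lesssim\Lambda\ell$, and
\[
\cD B_{c_1}-\ul GB_{c_2}\equiv B_{-i\Omega c_1-\sigma(k)^2c_2}=B_{q_1+\nu^2c_2}\equiv B_{q_1}.
\]
Only the gradient of the second equation is needed. With $c_2'=ikc_2+\nu\nabla_Xc_2\in\Sigma^0$,
\[
\nabla\cD B_{c_2}\equiv\cD B_{c_2'}\equiv-iB_{\Omega c_2'}\equiv-i\nabla B_{\Omega c_2}=\nabla(B_{q_2}-B_{c_1}).
\]
In the third step we used $c_2\nabla_X\Omega\in\Sigma^0$.
\end{proof}

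\begin{prop}[Consistency]\label{consistency}
Let $\bZ^a=(Z^a,b)$ and $R^a=\partial_tZ^a-F(\bZ^a)$. On $[0,T_*/\nu]$ and for all $s\ge1$,
\[
\|R^a\|_s\lesssim\nu^3\Lambda^2\ell,\qquad \|Z^a-\ul Z\|_{s,\infty}+\|\nabla\bZ^a\|_{s,\infty}\lesssim\nu\Lambda .
\]
The data \eqref{data} differ from $Z^a(0)$ by $O(\nu^2\Lambda\ell)$ in $\|\cdot\|_s$.
\end{prop}

\begin{proof}
Put $u=\nu u_1+\nu^2u_2$. Then $\|u\|_s\lesssim\nu\ell$. By the Sobolev embedding and $\nu\ell\le1$, we also have $\|u\|_{s,\infty}\lesssim\nu\Lambda$. This gives the second estimate. By Taylor's formula and \eqref{multiest},
\[
F(\bZ^a)=F(\ul\bZ)+dF(\ul\bZ)u+\nu^2Q+\tfrac12d^2F(\ul\bZ)(\nu^2u_2,\,u+\nu u_1)+O(\nu^3\Lambda^2\ell).
\]
The fourth term is also $O(\nu^3\Lambda^2\ell)$. The remaining claims follow from \eqref{bgres} and Lemmas \ref{first} and \ref{second}.
\end{proof}

\section{A priori estimates}\label{S4}

The Sobolev embedding bounds the time integral in the next proposition by $\nu^{-1}\rho$. We gain a power of $\nu$ by freezing the coefficients on short time intervals. This device comes from the Strichartz theory of quasilinear equations \cite{BC}, and was used for gravity water waves in \cite{ABZ}.

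\begin{prop}\label{strichartz}
For every integer $n\ge1$ there is $\delta>0$ with the following property. Let $t_1\le T_*/\nu$, and suppose that $\|r\|_{n+2}\le\rho$ and $\|(\partial_t-\cL)r\|_1\le\nu^{1/2}\rho$ on $[0,t_1]$. Then
\[
\int_0^{t_1}\|r\|_{n,\infty}\,dt\lesssim\nu^{\delta-1}\rho .
\]
\end{prop}

\begin{proof}
Write $r=(\eta,\phi)$, $v=\nabla\phi$ and $y=(\eta,v)$. Let $K\ge2$, and let $\Pi$ be a smooth radial cutoff to the frequencies $K^{-1}\lesssim|\xi|\lesssim K$. Bernstein's inequalities give
\begin{equation}\label{bern}
\|r\|_{n,\infty}\lesssim K^{-1/2}\rho+K^n|\Pi y|_{0,\infty}.
\end{equation}
Below, $C$ denotes an absolute exponent. Let $I\subset[0,t_1]$ be an interval with left endpoint $t_0$ and length at most $\tau=\nu^{-1/4}$.

\smallskip\noindent\underline{Step 1.} \emph{Freezing the coefficients.}
By Lemma \ref{slowG}(i), both $\cD\eta+\theta(X,D)\nabla\cdot v$ and $\cD v+\nabla\eta$ are $O(\nu^{1/2}\rho)$ in $|\cdot|_0$. Take $\beta\in C_c^\infty(\R^d)$ equal to one on $[0,1]^d$. For $j\in\mathbb Z^d$ set
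\[
\beta_j(x)=\beta(\nu^{1/2}x-j),\qquad y_j=(\eta_j,v_j)=\beta_jy .
\]
Let $U_j,\theta_j,\sigma_j$ be the values of $U,\theta,\sigma$ at $(t,x)=(t_0,\nu^{-1/2}j)$. On $I\times\operatorname{supp}\beta_j$ the functions $h$ and $U$ vary by $O(\nu^{1/2})$, and $\nabla\beta_j=O(\nu^{1/2})$. Hence, in $|\cdot|_0$ and uniformly in $j$,
\[
(\partial_t+U_j\cdot\nabla)\eta_j+\theta_j(D)\nabla\cdot v_j,\qquad (\partial_t+U_j\cdot\nabla)v_j+\nabla\eta_j,\qquad \operatorname{curl}v_j
\]
are $O(\nu^{1/2}\rho)$. Put $y_j^\pm=\Pi(\eta_j\pm\sigma_j(D)|D|^{-2}D\cdot v_j)$. Duhamel's formula and Bernstein's inequality give, on $I$ and in $L^\infty$,
\[
y_j^\pm=g_j^\pm+O(K^C\nu^{1/4}\rho),\qquad g_j^\pm(t)=e^{-i(t-t_0)(U_j\cdot D\pm\sigma_j(D))}y_j^\pm(t_0).
\]
We recover $\Pi y_j$ from $y_j^\pm$ and $\Pi\operatorname{curl}v_j$ by multipliers of norm $O(K^C)$ on $L^\infty$. Moreover $[\Pi,\beta_j]$ is $O(K^C\nu^{1/2})$ from $L^2$ to $L^\infty$. Therefore
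\[
|\Pi y|_{0,\infty}\lesssim K^C\Big(\sup_{j,\pm}|g_j^\pm|_{0,\infty}+\nu^{1/4}\rho\Big).
\]

\smallskip\noindent\underline{Step 2.} \emph{Dispersion.}
Apply the van der Corput lemma in the radial variable, with the lower bound on $|\sigma''|$ from Lemma \ref{disp}. On the frequencies considered, the kernel of the free group is $O(K^C\langle t\rangle^{-1/2})$. The $TT^*$ argument and Young's inequality in time give
\[
\|g_j^\pm\|_{L^2(I;L^\infty)}\lesssim K^C\tau^{1/4}|y_j(t_0)|_0 .
\]
Since $\sum_j|y_j(t_0)|_0^2\lesssim\rho^2$, we may bound the supremum over $j$ by the square sum. The Cauchy-Schwarz inequality in time then yields
\[
\int_I|\Pi y|_{0,\infty}\,dt\lesssim K^C(\tau^{3/4}+\tau\nu^{1/4})\rho\lesssim K^C\nu^{1/16}\tau\rho .
\]
Summing over $O((\nu\tau)^{-1})$ intervals and using \eqref{bern}, we bound the integral in the statement by a constant times $\nu^{-1}(K^{-1/2}+K^{n+C}\nu^{1/16})\rho$. It remains to choose for $K$ a small power of $\nu^{-1}$.
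\end{proof}

\section{Estimates on the difference of the exact and approximate solutions}\label{S5}

We need an energy estimate that loses no derivative and whose growth rate involves only $L^\infty$ norms. We follow the quasilinearization by good unknowns of \cite{Iguchi} and \cite[Chapter 4]{Lannes}.

Let $k_1$ be an absolute integer, large compared with $k_0$. For $m\ge2k_1+6$ put $n=\lceil m/2\rceil+k_1$, so that $n+2\le m$. Let $Z$ be a smooth solution of $\partial_tZ=F(\bZ)$, and write $r=Z-Z^a=(r_1,r_2)$. With $G,w,V,\fa$ evaluated at $\bZ$, define
\begin{gather*}
\eta_\gamma=\partial^\gamma r_1,\qquad \phi_\gamma=\partial^\gamma r_2-w\,\partial^\gamma r_1,\\
\cE=\sum_{|\gamma|\le m}\big[(\fa\eta_\gamma,\eta_\gamma)+(G\phi_\gamma,\phi_\gamma)\big],\qquad \cB=\nu\Lambda+\|r\|_{n,\infty}.
\end{gather*}

\begin{prop}\label{energy}
Assume that $1+\zeta-b\ge h_0/2$ and $\cB\le B_0$. Then $|\fa-1|_{0,\infty}\lesssim\cB$. If moreover $\fa\ge\frac12$, then
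\[
\|r\|_m\lesssim\cE^{1/2}\lesssim\|r\|_{m+1},\qquad \frac{d}{dt}\cE\lesssim\cB\,\cE+\|R^a\|_{m+1}\,\cE^{1/2}.
\]
The constants depend on $m$ and $B_0$.
\end{prop}

\begin{proof}
\underline{Step 1.} \emph{The coefficients.}
By Proposition \ref{consistency}, $\|\nabla\bZ\|_{n-1,\infty}\lesssim\cB$. The maps of Corollary \ref{multi} commute with translations. The gradient of each is thus its differential applied to $\nabla\bZ$, which is $O(\cB)$. Apply this to $\cV\psi$ and to the second component of $F$. We get $\|\partial_tZ\|_{s,\infty}\lesssim\cB$ for $1\le s\le n-k_0-1$. The coefficient $\fa=1+dw(\bZ)F(\bZ)+V\cdot\nabla w$ is also a smooth function of $\bZ$, with a fixed loss of derivatives, and it commutes with translations. For $k_1$ large enough we conclude that
\begin{equation}\label{coef}
|\fa-1|_{0,\infty}+|\nabla_{t,x}(\zeta,b,w,V,\fa)|_{2,\infty}\lesssim\cB .
\end{equation}

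\smallskip\noindent\underline{Step 2.} \emph{The norms.}
The upper bound on $\cE$ follows from Lemma \ref{elliptic}. For $|\alpha|\le m-1$ we have $\partial_j\phi_\alpha=\phi_{\alpha+e_j}-(\partial_jw)\eta_\alpha$, and so
\begin{equation}\label{half}
|\eta_\alpha|_1+|\nabla\phi_\alpha|_{1/2}\lesssim|\eta_\alpha|_1+|\fP\phi_\alpha|_1\lesssim\cE^{1/2}.
\end{equation}
Since $\partial^\alpha r_2=\phi_\alpha+w\eta_\alpha$, this gives $\|r\|_m\lesssim\cE^{1/2}$.

\smallskip\noindent\underline{Step 3.} \emph{Quasilinearization.}
We claim that for $|\gamma|\le m$
\begin{equation}\label{quasi}
\partial^\gamma\big(F(\bZ)-F(\bZ^a)\big)=dF(\bZ)\partial^\gamma r+(f_1,f_2),\qquad |f_1|_0+|f_2-wf_1|_{1/2}\lesssim\cB\,\cE^{1/2}.
\end{equation}
For $\gamma\ne0$, translation invariance and the chain rule express $\partial^\gamma F(\bZ)$ as a sum of terms $d^jF(\bZ)(\partial^{\gamma_1}\bZ,\dots,\partial^{\gamma_j}\bZ)$, with $\gamma_i\neq0$ and $\sum\gamma_i=\gamma$. Substitute $\bZ=\bZ^a+r$ in the arguments. From the terms whose arguments contain no $r$, subtract the corresponding terms of $\partial^\gamma F(\bZ^a)$ and use the fundamental theorem of calculus. For $\gamma=0$, use Taylor's formula. In all cases $(f_1,f_2)$ is a sum of terms
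\[
d^jF(\bZ^a+\lambda r)(\partial^\alpha r,Y_2,\dots,Y_j),\qquad j\ge2,\quad|\alpha|\le m-1,
\]
taken at $\lambda=1$ or integrated over $\lambda\in[0,1]$ against a bounded weight. We have placed the highest derivative of $r$ first. Each $Y_i$ is then a derivative of $\bZ^a$ of positive order, or a derivative of $r$ of order at most $m/2$. Hence $\|Y_i\|_{k_0+2,\infty}\lesssim\cB$.

If $|\alpha|\le m-2$, estimate \eqref{multiest} with $s=1$ bounds both components in $H^1$ by $\cB\|r\|_m$, which suffices. If $|\alpha|=m-1$, then $j=2$ and $\lambda=1$. Let a prime denote the derivative in the direction $Y_2$, with $u=\partial^\alpha r$ held fixed. By \eqref{dF} the term equals
\[
-V'\cdot\nabla u+(1,w)\,\Gamma'+(0,w')\,\Gamma .
\]
Its first component is $O(\cB\|r\|_m)$ in $L^2$, by \eqref{multiest} with $s=0$. In the second component minus $w$ times the first, $\Gamma'$ cancels. What is left is
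\[
-V'\cdot(\nabla\phi_\alpha+\eta_\alpha\nabla w)+w'\,(G\phi_\alpha-\eta_\alpha\nabla\cdot V).
\]
By \eqref{half} and Lemma \ref{elliptic}, this is $O(\cB\cE^{1/2})$ in $H^{1/2}$. This proves \eqref{quasi}.

\smallskip\noindent\underline{Step 4.} \emph{The energy identity.}
We have $\partial_tr=F(\bZ)-F(\bZ^a)-R^a$. By \eqref{quasi}, the pair $(\eta,\phi)=(\eta_\gamma,\phi_\gamma)$ solves \eqref{good} with right-hand sides $g_1,g_2$ such that
\[
|g_1|_0+|\fP g_2|_0\lesssim\cB\,\cE^{1/2}+\|R^a\|_{m+1}.
\]
Multiply the two equations by $\fa\eta$ and $G\phi$ and add. The terms $(\fa\eta,G\phi)$ cancel, and
\begin{align*}
\frac12\frac d{dt}\big[(\fa\eta,\eta)+(G\phi,\phi)\big]
&=\tfrac12\big((\partial_t\fa+V\cdot\nabla\fa-\fa\nabla\cdot V)\eta,\eta\big)+\tfrac12([\partial_t,G]\phi,\phi)\\
&\quad-(G\phi,V\cdot\nabla\phi)+(\fa\eta,g_1)+(G\phi,g_2).
\end{align*}
We conclude by \eqref{coef}, \eqref{comm} and $|(G\phi,g_2)|\lesssim|\fP\phi|_0|\fP g_2|_0$.
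\end{proof}

\section{Long time existence for \eqref{WW}}\label{S6}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $m=2k_1+6$, the corresponding $n$, and the exponent $\delta$ of Proposition \ref{strichartz}. Fix $0<\kappa_0<\min(\delta,\frac14)$ and put
\[
\rho=\nu^{2-\kappa_0}\ell\le\nu^{1-\kappa_0}.
\]
By Proposition \ref{consistency}, $\|r(0)\|_{m+1}\lesssim\nu^2\Lambda\ell=o(\rho)$. As long as $\|r\|_m\le\rho$, we have $\cB\lesssim\nu\Lambda+\rho=o(1)$. For small $\nu$ the depth is then at least $h_0/2$, and $\fa\ge\frac12$. In particular the local existence theorem applies.

For fixed $\nu$, all Sobolev norms of the solution stay bounded as long as $\|r\|_m\le\rho$. Indeed, the quantity $\cB$ of order $m'+1$ is controlled by $\|r\|_{m'}$ for every $m'\ge m$. So Proposition \ref{energy} can be applied at the orders $m+1,m+2,\dots$ in turn. It thus suffices to show that if $\|r\|_m\le\rho$ on $[0,t_1]\subset[0,T_*/\nu]$, then $\|r\|_m\le\rho/2$ there.

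By \eqref{multiest}, \eqref{bgres} and Proposition \ref{consistency}, for small $\nu$,
\[
\|(\partial_t-\cL)r\|_1\le C(\nu\Lambda+\rho)\rho+C\nu^3\Lambda^2\ell\le\nu^{1/2}\rho .
\]
Proposition \ref{strichartz} then gives
\[
\int_0^{t_1}\cB\,dt\lesssim\Lambda+\nu^{\delta-1}\rho\le\Lambda+\nu^{\delta-\kappa_0}\lesssim\Lambda .
\]
By Proposition \ref{energy} and Gr\"onwall's inequality,
\begin{equation}\label{error}
\|r(t)\|_m\lesssim e^{C\Lambda}\big(\nu^2\Lambda\ell+\nu^{-1}\nu^3\Lambda^2\ell\big)\lesssim e^{C'\Lambda}\nu^2\ell .
\end{equation}
This is at most $\rho/2$ for small $\nu$. Hence the solution exists on $[0,T_*/\nu]$ and satisfies \eqref{error} there. Together with Lemmas \ref{first} and \ref{second}, this yields
\begin{equation}\label{final}
\|Z-\ul Z-\nu u_1\|_m+\big\|Z-\ul Z-\sqrt2\,\nu\,(\re\mathsf S_+A,\ \im\mathsf S_-A)\big\|_m\lesssim e^{C\Lambda}\nu^2\ell .
\end{equation}
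Since $\nabla\psi=\nabla_X\Psi$ and $|\cdot|_0=\ell\|\cdot\|_{L^2}$, the theorem follows.
\end{proof}

\section{Justification of \eqref{action} and \eqref{mean} as a water waves model}\label{S7}

We first express both quantities in \eqref{obs} as quadratic forms in $A_0$. Fix $T$ and $\varphi$. Let $(\varphi_1,\varphi_2)$ be the solution on $[0,T]$, equal to $\varphi$ at time $T$, of
\begin{equation}\label{dual}
\begin{cases}
\partial_T\varphi_1+U\cdot\nabla_X\varphi_1+\nabla_X\cdot\varphi_2=0,\\
\partial_T\varphi_2+U\cdot\nabla_X\varphi_2+\varphi_2\nabla_X\cdot U-\varphi_2\cdot\nabla_XU+h\nabla_X\varphi_1=0 .
\end{cases}
\end{equation}
This linear system is symmetrizable, so $(\varphi_1,\varphi_2)$ is slow. The sum of the three terms containing $U$ in the second line differs from $U\nabla_X\cdot\varphi_2$ by a divergence-free field. Thus \eqref{dual} is the adjoint of \eqref{mean} on velocities that are gradients. Define
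\[
p_\varphi=\int_0^T\Big[\chi(\xi)\big(\xi\cdot\nabla_X\varphi_1+\partial_h\sigma\,\nabla_X\cdot\varphi_2\big)\Big](T')\circ\cR_{T'}\,dT' .
\]
The measure $N_0$ is supported in $\R^d\times\mathcal C_0$, so $N(T)$ is its image under $\cR_T$. The field $U^\sharp$ is a gradient. Hence
\begin{equation}\label{limits}
\int p\,dN(T)=\int p\circ\cR_T\,dN_0,\qquad \langle(\zeta^\sharp,U^\sharp)(T),\varphi\rangle=\int p_\varphi\,dN_0 .
\end{equation}

\begin{prop}\label{reduction}
Uniformly over admissible amplitudes and $T\in[0,T_*]$,
\begin{align*}
\langle\Op(p)a(T),a(T)\rangle&=\langle\Op(p\circ\cR_T)A_0,A_0\rangle+O(e^{C\Lambda}\nu),\\
\langle\mathbf Y(T),\varphi\rangle&=\langle\Op(p_\varphi)A_0,A_0\rangle+O(e^{C\Lambda}\nu).
\end{align*}
\end{prop}

\begin{proof}
The operators $\mathsf S_\pm$ are real, and $\|\mathsf S_\mp\mathsf S_\pm A-A\|_{L^2}\lesssim\nu$. So \eqref{final} gives $\|a-A\|_{L^2}\lesssim e^{C\Lambda}\nu$, and the first formula follows from \eqref{egorov}. For the second, \eqref{final} is not enough, because its error is as large as the mean flow. We use the divergence structure of the equations.

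\smallskip\noindent\underline{Step 1.} \emph{The equation for the induced flow.}
Write $\nu^{-2}(Z-Z^0)=(\eta,\phi)$ and $v=\nabla\phi$, so that $\mathbf Y=(\eta,v)$. Estimate \eqref{final} holds for $Z$, and for $Z^0$ with $u_1=0$. Hence $\|(\eta,\phi)\|_m\lesssim\ell/\nu$. We expand $F$ at $\ul\bZ$, using \eqref{multiest} and \eqref{final}:
\[
\partial_t(\eta,\phi)=dF(\ul\bZ)(\eta,\phi)+Q+(\nabla\cdot e_3,e_4),\qquad |e_3|_0+|e_4|_0\lesssim e^{C\Lambda}\nu\ell .
\]
Call a function \emph{negligible} if its pairing $\langle\cdot,\cdot\rangle$ with slow functions is $O(e^{C\Lambda}\nu)$. If $|f|_0\lesssim e^{C\Lambda}\ell$, then $\nu f$ and $\nabla f=\nu\nabla_Xf$ are negligible. By \eqref{dF} and Lemma \ref{quad}, up to negligible terms inside the parentheses,
\begin{align*}
&\partial_T\eta+\nabla_X\cdot\big(\ul\cV\phi-\ul\cV g+U\eta+\eta_1\nabla\phi_1\big)=0,\qquad g=\ul w\eta+\eta_1\ul G\phi_1,\\
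&\partial_Tv+\nabla_X\big(\eta+U\cdot v-\ul w\Gamma+\tfrac12|\nabla\phi_1|^2-\tfrac12(\ul G\phi_1)^2\big)=0 .
\end{align*}
Here $\Gamma=\ul G(\phi-\ul w\eta)-\eta\nabla\cdot\ul V$. Up to $O(\nu\ell)$ in $|\cdot|_0$, we have $\ul w\Gamma=-\nabla\cdot[\ul w\,\ul\cV(\phi-\ul w\eta)]$, and the bracket is $O(\ell)$. So $\ul w\Gamma$ is negligible. Next, the symmetry of $\ul G$ and Lemma \ref{slowG}(iii) give
\[
\langle\ul\cV f,\nabla_X\varphi_1\rangle=\langle\nabla f,\ h\nabla_X\varphi_1+\nu^2R\rangle,\qquad R\text{ slow}.
\]
We have $|g|_0\lesssim\Lambda\ell$ and $|v|_0\lesssim\ell/\nu$. When testing with $\varphi_1$, we may therefore drop $\ul\cV g$ and replace $\ul\cV\phi$ by $hv$. Finally, $\mathbf Y(0)$ has its spectrum in an annulus up to $O(\nu^\infty)$, so its pairing with a slow function is $O(\nu^\infty)$. Testing the two equations with the solution of \eqref{dual}, we obtain
\begin{equation}\label{duality}
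\langle\mathbf Y(T),\varphi\rangle=\int_0^T\Big[\langle\eta_1\nabla\phi_1,\nabla_X\varphi_1\rangle+\tfrac12\big\langle|\nabla\phi_1|^2-(\ul G\phi_1)^2,\nabla_X\cdot\varphi_2\big\rangle\Big]dT'+O(e^{C\Lambda}\nu).
\end{equation}

\smallskip\noindent\underline{Step 2.} \emph{Phase averaging.}
Insert \eqref{modes} in \eqref{duality}. The terms with equal signs are of the form $B_q$ with $q$ regular and $|\Omega|\gtrsim1$. By Proposition \ref{bilinear}(iii),
\[
B_q\equiv\cD B_{iq/\Omega}=\nu\,(\partial_T+U\cdot\nabla_X)B_{iq/\Omega}.
\]
After an integration by parts in $(T',X)$, these terms contribute $O(\nu\Lambda)$. By the symbolic calculus, the terms with opposite signs add up to
\[
\int_0^T\Big\langle\Op\Big(\chi\,\xi\cdot\nabla_X\varphi_1+\chi\,\frac{|\xi|^2-\sigma^4}{2\sigma}\,\nabla_X\cdot\varphi_2\Big)A,\ A\Big\rangle dT'+O(\nu).
\]
Now $2\sigma\partial_h\sigma=|\xi|^2(1-\tanh^2(h|\xi|))=|\xi|^2-\sigma^4$. We conclude by \eqref{egorov}.
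\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The symbols $p\circ\cR_T$ and $p_\varphi$ have compact support in $\xi$. They tend to zero with all their derivatives as $|X|\to\infty$. They are thus limits of compactly supported symbols in every $C^j$ norm, and the convergence defining $N_0$ extends to them. The theorem follows from Proposition \ref{reduction} and \eqref{limits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Write \eqref{gauss} as $A_0=\mathsf KW$. The operator $\mathsf K:L^2_\xi\to L^2_x$ is $\chi_0(D)n_0(X,D)$ composed with a multiple of the inverse Fourier transform. Its operator norm is $O(1)$ and its Hilbert-Schmidt norm is $O(\ell)$.

\smallskip\noindent\underline{Step 1.} \emph{Quadratic forms.}
Let $q(X,\xi)$ have bounded derivatives, and put $\mathcal Q=\langle\Op(q)A_0,A_0\rangle$. With $e_\xi=\chi_0(D)[n_0(X,\xi)e^{ix\cdot\xi}]$,
\[
\mathbb E\,\mathcal Q=\int\langle\Op(q)e_\xi,e_\xi\rangle\,d\xi=\iint qN_0\,dX\,d\xi+O(\nu).
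\]
The variance of $\mathcal Q$ is $\nu^{2d}\|\mathsf K^*\Op(q)\mathsf K\|_{\rm HS}^2\lesssim\nu^d$. All $L^r$ norms, $r<\infty$, are equivalent on the second Wiener chaos \cite[Chapter 5]{Janson}. By Markov's inequality,
\begin{equation}\label{conc}
\mathbb P\Big(\Big|\mathcal Q-\iint qN_0\Big|>\nu^{d/2-\kappa}\Big)=O(\nu^\infty)\qquad\text{for each }\kappa>0,
\end{equation}
uniformly for $q$ in bounded sets of symbols. Taking $q=1$ shows that $\|A_0\|_{L^2}\le M$ outside an event of probability $O(\nu^\infty)$.

\smallskip\noindent\underline{Step 2.} \emph{The uniform bound.}
We use the gain of integrability under randomization, as in \cite{BT}. By unitarity and \eqref{loc}, $\mathsf U(T)\chi_0(D)$ is bounded from $L^2$ to every $H^s$. By \eqref{amp}, so is its $t$-derivative. Let $f$ be $A$ or one of its first derivatives in $(t,x)$. Then $f(t,x)$ is a centered Gaussian variable. Its variance $\varsigma(t,x)^2$ is $O(1)$ by the Sobolev embedding, and $\int\varsigma^2dx\lesssim\ell^2$ by the Hilbert-Schmidt bound. No information on the rays is used here. For $r\ge4$ it follows that
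\[
\mathbb E\int_0^{T_*/\nu}\!\!\int|f|^r\,dx\,dt\le(Cr)^{r/2}\,\nu^{-d-1}.
\]
The embedding $W^{1,r}\subset L^\infty$ on unit cubes of $\R^{1+d}$ holds with a constant independent of $r\ge4$. Hence
\[
\mathbb P\big(\sup|A|>\Lambda\big)\le\nu^{-d-1}\big(C\sqrt r/\Lambda\big)^r .
\]
Choose $r=(\Lambda/eC)^2$. The right-hand side becomes $\nu^{-d-1}\exp(-c|\log\mu|^{3/2})$, which is $O(\nu^\infty)$.

Thus $A_0$ is admissible outside an event of probability $O(\nu^\infty)$. We apply \eqref{conc} to $q=p\circ\cR_T$ and to $q=p_\varphi$. Since $d\le2$, Proposition \ref{reduction} and \eqref{limits} give the stated rate.
\end{proof}

\end{document}
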